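\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\ZZ{\mathbb{Z}}
\def\D{\mathcal{D}}\def\h{\mathcal{H}}\def\P{\mathcal{P}}\def\E{\mathcal{E}}
\def\Hit{\mathfrak{B}}\def\disc{\mathbb{D}}
\def\Stab{\operatorname{Stab}}\def\Aut{\operatorname{Aut}}\def\ST{\operatorname{ST}}
\def\Hom{\operatorname{Hom}}\def\Ext{\operatorname{Ext}}\def\Im{\operatorname{Im}}

\title[Stability conditions from spectral curves]
{Stability conditions and spherical twist groups from spectral curves of arbitrary rank}
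\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth plane curve $y^n-z^m+(\text{terms of lower weight})=0$ determines a stability condition on the 3-Calabi-Yau category of the grid quiver $A_{n-1}\square A_{m-1}$, with central charge given by the periods of $y\,dz$. This extends the Bridgeland-Smith construction for the disc to every rank, over the whole Hitchin base. Moreover, the discriminant complement of the singularity $y^n-z^m$ is locally biholomorphic to the stability space, and its monodromy is the spherical twist group. The main tool is a Hartogs type extension theorem for families of stability conditions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The periods of a Calabi-Yau threefold are expected to be the central charges of a stability condition on an associated 3-Calabi-Yau category. We prove this for the threefolds $x_1x_2=F(y,z)$, where $F$ is a deformation of $y^n-z^m$ and the category is given by a quiver with potential.

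\subsection{Motivation}
Bridgeland and Smith \cite{BS} showed that a meromorphic quadratic differential with simple zeros defines a stability condition on the 3-Calabi-Yau category of a marked surface. The central charge consists of the periods of the spectral double cover. Their theorem turns questions about autoequivalences into questions about moduli spaces. For unpunctured surfaces, Qiu and Zhou \cite{QZ} found finite presentations of the spherical twist groups, and King and Qiu \cite{KQ1} used them to prove that the principal component of the stability space is simply connected. See \cite{QZv,CHQY} for recent developments.

A quadratic differential is a point in the base of a Hitchin system of rank two. The same picture is expected in every rank: a smooth spectral curve should give a stability condition, and a loop of smooth spectral curves should give a product of spherical twists. This expectation comes from the work of Gaiotto, Moore and Neitzke \cite{GMN} and of Kontsevich and Soibelman \cite{KS}. Categories for it were constructed by Goncharov \cite{Go} and studied by Smith \cite{Sm}.

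The proof in rank two does not carry over. It reads off a heart from the triangulation cut out by generic trajectories. In higher rank the trajectories cross and branch, and there is no known procedure that produces a heart from an arbitrary spectral curve.

\subsection{Spectral curves and quivers with potential}
Fix integers $n,m\geq3$ and put $\mu=(n-1)(m-1)$. Consider the miniversal deformation
\begin{equation}\label{eq:F}
F_t(y,z)=y^n-z^m+\sum_{0\leq i\leq n-2,\ 0\leq j\leq m-2}t_{ij}\,y^iz^j,\qquad t\in\C^\mu .
\end{equation}
The \emph{Hitchin base} $\Hit\subset\C^\mu$ is the subspace where only monomials with $i/n+j/m<1$ occur. Any polynomial $y^n-z^m+(\text{terms of lower weight})$ can be brought into $\Hit$ by a change of coordinates preserving $dy\wedge dz$. The corresponding curves are the spectral curves of a rank $n$ Hitchin system on $\mathbb{P}^1$ with one irregular pole.

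For $t\in\Hit$ let $X_t$ be the affine curve $F_t=0$. For small $t\in\C^\mu$ let $X_t$ be the part of this curve in a Milnor ball. Let $\Delta$ be the discriminant, where $X_t$ is singular.

On the algebraic side, let $Q=A_{n-1}\square A_{m-1}$ be the $(n-1)\times(m-1)$ grid, oriented so that each unit square is a cycle, and let $W$ be the sum of these cycles. Let $\D$ be the finite dimensional derived category of the Ginzburg dg algebra of $(Q,W)$. We write $\Stab^\circ(\D)$ for the principal component of its stability space.

\begin{theorem}\label{thm:intro}
Let $M$ be either $\Hit\setminus\Delta$, or $B\setminus\Delta$ for a suitable neighbourhood $B$ of $0\in\C^\mu$. On the universal cover of $M$ there are a holomorphic map
\[\sigma\colon\widetilde M\to\Stab^\circ(\D)\]
and a flat isometry $\iota\colon H_1(X_t,\ZZ)\to K_0(\D)$ such that
\begin{equation}\label{eq:main}
Z_{\sigma(t)}(\iota\gamma)=\oint_\gamma y\,dz\qquad\text{for all }\gamma\in H_1(X_t,\ZZ).
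\end{equation}
The map $\sigma$ is an immersion in the first case and a local biholomorphism in the second. The deck group acts through autoequivalences of $\D$, and in the second case it acts on $\Stab^\circ(\D)$ as the spherical twist group.
\end{theorem}

All stability conditions in this paper satisfy the support property. So the theorem says in particular that no stable object becomes massless away from the discriminant.

We construct hearts only along a two dimensional family of curves, given by Chebyshev polynomials, and near it. The remaining stability conditions are forced to exist by complex analysis. Spaces of stability conditions are pseudoconvex, so a family defined near a punctured complex plane extends across the puncture. This step, Theorem~\ref{thm:ext}, holds for any triangulated category whose Grothendieck group is a lattice.

\subsection{Relation with earlier work}
For $n=2$ the correspondence is the disc case of \cite{BS}; see also \cite{BQS,Ik}. The cases $\{n,m\}=\{3,3\},\{3,4\},\{3,5\}$ are mutation equivalent to Dynkin quivers, whose stability spaces are described in \cite{QW}. Haiden, Katzarkov and Simpson \cite{HKS} proposed a general approach through spectral networks and carried it out in examples. To our knowledge, stability conditions have not previously been constructed over the entire Hitchin base in a family of unbounded rank.

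Several ingredients come from elsewhere. The quiver $Q$ was attached to these singularities by Cecotti, Neitzke and Vafa \cite{CNV}. The use of Chebyshev polynomials to compute vanishing cycles goes back to Gusein-Zade \cite{GZ}. The mutation in Lemma~\ref{lem:grid} is the one behind Zamolodchikov periodicity \cite{Ke}. That stability spaces should be Stein is a folklore expectation, and the proof of Lemma~\ref{lem:max} is modelled on split attractor flows \cite{De,KS}.

We do not treat other Riemann surfaces, and we do not prove that $\sigma$ is injective. We also do not compare stable objects with spectral networks.

\subsection{Context and notations}
Section~\ref{sec:pre} collects the results that we quote. Section~\ref{sec:ext} proves the extension theorem. Section~\ref{sec:cheb} treats the Chebyshev curves, using an estimate proved in Appendix~\ref{app}. Section~\ref{sec:main} combines the two. The main results are:
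\begin{description}
\item[Theorem~\ref{thm:ext}] Extension of families of stability conditions.
\item[Theorem~\ref{thm:main}] Stability conditions from all smooth spectral curves.
\item[Corollary~\ref{cor:ST}] The spherical twist group as a monodromy group.
\end{description}
We use the following conventions.
\begin{itemize}
\item \textbf{Phases:} a number in $\R_{>0}e^{i\pi\phi}$ has phase $\phi$ and argument $\pi\phi$.
\item \textbf{Arrows:} the number $a_{vw}$ of arrows $v\to w$ equals $\dim\Ext^1(S_v,S_w)$.
\item \textbf{Intersection form:} its sign is such that the Picard-Lefschetz transformation along $\delta$ is $\gamma\mapsto\gamma+\langle\delta,\gamma\rangle\delta$.
\item \textbf{Sections} are always continuous, and $\disc$ is the open unit disc.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Quivers with potential and tilting}\label{sec:tilt}
Let $(Q,W)$ be a quiver with potential without loops or 2-cycles, and let $\D(Q,W)$ be the finite dimensional derived category of its complete Ginzburg dg algebra over $\C$. This category has a standard heart $\h$ of finite length. Its simples $S_v$ are 3-spherical and form a basis of $K_0$, and $\chi(S_v,S_w)=a_{wv}-a_{vw}$. The spherical twist $\Phi_v$ along $S_v$ acts on $K_0$ by $x\mapsto x-\chi(S_v,x)[S_v]$. The $\Phi_v$ generate the \emph{spherical twist group} $\ST$.

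Let $I$ be a set of pairwise non-adjacent vertices. Let $\mathcal T\subset\h$ be the torsion class of direct sums of the $S_k$, $k\in I$, and let $\mathcal F$ be the corresponding torsion-free class. Put $\h_I^\flat=\langle\mathcal F,\mathcal T[-1]\rangle$. We use the following facts from \cite[Theorem~3.2]{KY}, \cite{KQ} and \cite[\S7]{BS}.
\begin{enumerate}
\item[(T1)] There is an equivalence $\D(\mu_I(Q,W))\to\D(Q,W)$ taking the standard heart to $\h_I^\flat$, where $\mu_I$ is mutation at all vertices of $I$. The simple at $k\in I$ goes to $S_k[-1]$. The simple at $v\notin I$ goes to the twist of $S_v$ along those $S_k$ with $a_{kv}>0$, which has class
\[[S_v]+\sum_{k\in I}a_{kv}[S_k].\]
\item[(T2)] Tilts at different vertices of $I$ commute, and tilting twice at $k$ gives $\Phi_k(\h)$. So for $l\in\ZZ^I$ there is a heart $\h_l$, obtained by tilting $l_k$ times at each $k$, and increasing $l_k$ by $2$ replaces $\h_l$ by $\Phi_k(\h_l)$.
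\end{enumerate}

From now on the vertices are the pairs $(i,j)$ with $1\leq i\leq n-1$ and $1\leq j\leq m-1$. An edge of the grid is \emph{horizontal} if it changes $i$, and \emph{vertical} if it changes $j$. For each of the two checkerboard colourings $c$, let $Q^c$ be the quiver whose horizontal arrows go from black to white and whose vertical arrows go from white to black. Let $W$ be the sum of the unit squares.

\begin{lemma}\label{lem:grid}
Mutating $(Q^c,W)$ at all black vertices gives, up to right equivalence, $(Q^{c'},W)$, where $c'$ is the opposite colouring.
\end{lemma}
\begin{proof}
Premutation \cite{DWZ} reverses every arrow and adds one arrow for each path of length two through a black vertex. Each such path lies in exactly one unit square. So a square acquires two opposite diagonals $p,p'$, and contributes
\[pp'+pr+p'r'=(p+r')(p'+r)-r'r\]
to the potential, up to cyclic permutation. Here $r'r$ is the reversed square. The reduced part is therefore $(Q^{c'},-W)$. Changing the sign of the vertical arrows with $i$ odd turns $-W$ into $W$.
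\end{proof}

Thus both colourings give the same category $\D$, up to equivalence.

\subsection{Stability conditions}
Let $\D$ be a triangulated category such that $\Lambda=K_0(\D)$ is free of finite rank, and fix a norm on $\Lambda\otimes\R$. For a stability condition $\sigma=(Z,\P)$ put
\[r(\sigma)=\inf\bigl\{|Z(E)|/\|E\| : E\text{ is $\sigma$-semistable}\bigr\}.\]
The support property says that $r(\sigma)>0$. The space $\Stab(\D)$ is Hausdorff, and $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(\Lambda,\C)$ \cite{Br}. We need three further facts.
\begin{enumerate}
\item[(S1)] The open ball of radius $r(\sigma)$ about $Z$, in the operator norm, lifts to a neighbourhood of $\sigma$. This follows from \cite[Theorem~1.2]{Ba}, applied to the quadratic forms $|Z|^2-\epsilon^2\|\cdot\|^2$ with $0<\epsilon<r(\sigma)$ and a Euclidean norm.
\item[(S2)] For a fixed object, stability is an open condition and semistability is a closed condition. Semistable objects have finite Jordan-H\"older filtrations. See \cite[\S7]{BS}.
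\item[(S3)] The function $r$ is continuous. Indeed, it is the infimum of $m_\sigma(E)/\|E\|$ over all objects of nonzero class, and the metric of \cite[\S8]{Br} bounds the variation of the logarithm of the mass $m_\sigma(E)$ uniformly in $E$.
\end{enumerate}
We take the norm to be Euclidean throughout.

Let $\h$ be a heart as in \S\ref{sec:tilt}. If $Z$ gives its simples phases in $(\psi-1,\psi]$, then there is a unique stability condition with central charge $Z$ and $\P(\psi-1,\psi]=\h$. It depends continuously on $Z$ while these phases stay in the open interval. The component containing these stability conditions, for the standard heart, is $\Stab^\circ(\D)$.

\begin{lemma}\label{lem:tilt}
In this situation let $\psi-1<\phi<\psi$. Suppose that $S_k$ has phase greater than $\phi$ for all $k\in I$, and that $Z$ gives the simples of $\h_I^\flat$ phases in $(\phi-1,\phi]$ modulo $2$. Then $\P(\phi-1,\phi]=\h_I^\flat$.
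\end{lemma}
\begin{proof}
Let $E\in\h$ be semistable of phase greater than $\phi$, and let $E'\in\mathcal F$ be its torsion-free quotient. Suppose $E'\neq0$. As a quotient of $E$, it has phase in $(\phi,\psi]$. As an object of $\h_I^\flat$, it has phase in $(\phi-1,\phi]$ modulo $2$. This is impossible. Hence $\P(\phi,\psi]=\mathcal T$, and $\P(\phi-1,\phi]$ is the tilt of $\h$ at $\mathcal T$.
\end{proof}

\subsection{Periods}\label{sec:periods}
We recall some standard facts on the family \eqref{eq:F}; see \cite{AGV,Lo}. Away from $\Delta$, the groups $H_t=H_1(X_t,\ZZ)$ form a local system of rank $\mu$. For small $t\in\Hit$, the two meanings of $X_t$ have the same homology. Put $Z_t(\gamma)=\oint_\gamma y\,dz$.
\begin{enumerate}
\item[(P1)] For small $t\notin\Delta$, the period map $t\mapsto Z_t$ is a local biholomorphism. Its partial derivatives are the periods of the forms $-y^iz^j\,dz/\partial_yF_t$, and these forms are a basis of $H^1(X_t,\C)$.
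\item[(P2)] Suppose that $t_0$ is small and $X_{t_0}$ has only nodes, with vanishing cycles $\delta_k$. Then the functions $x_k=Z_t(\delta_k)$ are part of a coordinate system at $t_0$, in which $\Delta=\{\prod x_k=0\}$. The monodromy about $x_k=0$ is $T_k(\gamma)=\gamma+\langle\delta_k,\gamma\rangle\delta_k$. For each $\gamma$, the function
\[Z_t(\gamma)-\frac1{2\pi i}\sum_k\langle\delta_k,\gamma\rangle\,x_k\log x_k\]
is holomorphic near $t_0$.
\end{enumerate}

\subsection{Riemann domains}
A \emph{Riemann domain} is a Hausdorff space $Y$ with a local homeomorphism $Y\to\C^N$. We say that it has the \emph{disc property} if the following holds. Whenever $g\colon\overline\disc\times[0,1]\to\C^N$ is continuous, and holomorphic in the first variable, every lift of $g$ to $Y$ over the complement of $\disc\times\{1\}$ extends to a lift over $\overline\disc\times[0,1]$. We use two classical theorems.

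\begin{theorem}[{Oka; see \cite[Chapter~2]{JP}}]\label{thm:Oka}
A connected Riemann domain with the disc property is a Stein manifold.
\end{theorem}

\begin{theorem}[{Grauert-Remmert \cite{GR}; see also \cite{Dl} and \cite[\S3.4]{JP}}]\label{thm:GR}
Let $U\subset\widehat U$ be domains in $\C^N$ such that $\widehat U$ is the envelope of holomorphy of $U$. Let $\Delta\subset\widehat U$ be a complex hypersurface. Then every holomorphic function on $U\setminus\Delta$ extends to $\widehat U\setminus\Delta$.
\end{theorem}

\begin{corollary}\label{cor:GR}
Let $U$, $\widehat U$ and $\Delta$ be as above, and let $Y$ be a Riemann domain with the disc property. Then every section of $Y$ over $U\setminus\Delta$ extends to $\widehat U\setminus\Delta$.
\end{corollary}
\begin{proof}
Since $U\setminus\Delta$ is connected, the section lands in one component of $Y$. This component is Stein, so it embeds as a closed submanifold of an affine space. Extend the coordinates of the section by Theorem~\ref{thm:GR}. By the identity theorem, the extension takes values in the submanifold and is again a section.
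\end{proof}

\section{An extension theorem for stability conditions}\label{sec:ext}

In this section $\D$ is any triangulated category such that $\Lambda=K_0(\D)$ is free of finite rank.

\subsection{A minimum principle}

\begin{lemma}\label{lem:max}
Let $\zeta\mapsto\sigma_\zeta$ be a continuous map $\overline\disc\to\Stab(\D)$ which is holomorphic on $\disc$. Then $r(\sigma_\zeta)$ attains its minimum on $\partial\disc$.
\end{lemma}
\begin{proof}
By (S3) and compactness, there is $c>0$ such that $|Z_\zeta(E)|\geq c$ for all $\zeta$ and all $\sigma_\zeta$-semistable $E$. Let $E$ be semistable at $\zeta_0$. We will find $\zeta\in\partial\disc$ with $r(\sigma_\zeta)\leq|Z_{\zeta_0}(E)|/\|E\|$.

The set of points at which $E$ is semistable is compact. Choose a point $\zeta_1$ of this set that minimises $|Z_\zeta(E)|$, and among such points take $|\zeta_1|$ maximal. If $|\zeta_1|=1$ we are done, so suppose $|\zeta_1|<1$.

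If $E$ were stable at $\zeta_1$, it would be semistable nearby. The modulus of the holomorphic function $Z_\zeta(E)$ would then have a nonzero local minimum at $\zeta_1$. So the function would be constant, contradicting the maximality of $|\zeta_1|$.

Hence $E$ has at least two Jordan-H\"older factors at $\zeta_1$. On these factors $|Z_{\zeta_1}|$ is additive and the norm is subadditive. So some factor $E_1$ satisfies
\[\frac{|Z_{\zeta_1}(E_1)|}{\|E_1\|}\leq\frac{|Z_{\zeta_0}(E)|}{\|E\|},\qquad |Z_{\zeta_1}(E_1)|\leq|Z_{\zeta_0}(E)|-c.\]
Repeat the argument with $(E_1,\zeta_1)$. By the second inequality, we reach the boundary after finitely many steps.
\end{proof}

\subsection{Stability conditions with prescribed periods}
Let $B\subset\C^N$ be a convex domain and $\Delta\subset B$ a hypersurface. Let $H$ be a local system of lattices on $B\setminus\Delta$, with a holomorphic family of homomorphisms $Z_t\colon H_t\to\C$.

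\begin{definition}
Let $\widetilde\E$ be the space of triples $(t,\iota,\sigma)$, where $t\in B\setminus\Delta$, the map $\iota\colon H_t\to\Lambda$ is an isomorphism, and $\sigma\in\Stab(\D)$ satisfies $Z_\sigma\circ\iota=Z_t$. Put $\E=\widetilde\E/\Aut\D$.
\end{definition}

The space $\widetilde\E$ is a Riemann domain over $B\setminus\Delta$. Two sections of it over a ball are equal or disjoint. Applying this to translates under $\Aut\D$, we see that $\E$ is also a Riemann domain, and that $\widetilde\E\to\E$ is a covering map. In particular, two sections of $\E$ over a connected set agree everywhere if they agree at one point.

\begin{proposition}\label{prop:disc}
The Riemann domain $\E$ has the disc property.
\end{proposition}
\begin{proof}
Let $g$ be as in the definition, with a lift over the complement of $\disc\times\{1\}$. The last disc $g(\overline\disc,1)$ lies in the convex hull of its boundary, hence in $B$. It misses $\Delta$, by Hurwitz's theorem applied to an equation of $\Delta$. So $H$ can be trivialised along $g$.

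The domain of the given lift is simply connected, so we can lift further to $\widetilde\E$. We obtain stability conditions $\sigma_{\zeta,s}$ whose central charges $Z_{\zeta,s}$ extend continuously to $\overline\disc\times[0,1]$. There is $\epsilon>0$ with $r(\sigma_{\zeta,s})\geq\epsilon$ on the compact set $\partial\disc\times[0,1]$. By Lemma~\ref{lem:max}, this bound holds on $\overline\disc\times[0,1)$ as well.

Choose $s_1<1$ such that $\|Z_{\zeta,s}-Z_{\zeta,s_1}\|<\epsilon/2$ for all $\zeta$ and all $s\geq s_1$. Applying (S1) to the $\sigma_{\zeta,s_1}$ extends the lift to $s=1$.
\end{proof}

\begin{theorem}[Extension]\label{thm:ext}
Suppose that $B$ is a product of balls about the origin in $\C^2\times\C^{N-2}$, and that $V=B\cap(\C^2\times\{0\})$ is not contained in $\Delta$. Let $s$ be a section of $\E$ over $V\setminus\Delta$. Assume that each $t_0\in V\cap\Delta$ with $t_0\neq0$ has a neighbourhood $O\subset B$ such that $s$ extends from $(O\cap V)\setminus\Delta$ to $O\setminus\Delta$.

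Then there is a neighbourhood $\widehat U$ of the origin such that $s$ extends from $(\widehat U\cap V)\setminus\Delta$ to a section of $\E$ over $\widehat U\setminus\Delta$.
\end{theorem}
\begin{proof}
Near a point of $V\setminus\Delta$, the section $s$ extends because $\E\to B$ is a local homeomorphism. Choose a closed shell $\{r_1\leq|x|\leq r_2\}\subset V$ with $0<r_1<r_2$. By compactness, it is covered by finitely many balls $V_i\subset V$ such that $s$ extends to a section $s_i$ over $(V_i\times B_\epsilon)\setminus\Delta$. Here $B_\epsilon$ is a small ball in $\C^{N-2}$.

If $V_i\cap V_j$ is nonempty, then $((V_i\cap V_j)\times B_\epsilon)\setminus\Delta$ is connected and meets $V$. So $s_i=s_j$ there. The $s_i$ therefore glue to a section over $U\setminus\Delta$, where
\[U=\{r_1<|x|<r_2\}\times B_\epsilon .\]
By Hartogs' theorem, the envelope of holomorphy of $U$ is $\widehat U=\{|x|<r_2\}\times B_\epsilon$. Now apply Proposition~\ref{prop:disc} and Corollary~\ref{cor:GR}. The extension agrees with $s$ on $(\widehat U\cap V)\setminus\Delta$, because this set is connected.
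\end{proof}

\section{Chebyshev curves}\label{sec:cheb}

We return to the family \eqref{eq:F} and the category $\D$ of the grid. We form $\E$ using the periods of \S\ref{sec:periods}, over a small neighbourhood of the origin.

\subsection{Seeds}
A \emph{seed} at $t\notin\Delta$ consists of a colouring $c$ and a basis $(\gamma_v)$ of $H_t$, indexed by the vertices, whose periods lie in an open half-plane. A seed determines a point of $\E$, as follows. Identify $\D$ with $\D(Q^c,W)$, put $\iota\gamma_v=[S_v]$, and take the stability condition with the standard heart and central charge $Z_t\circ\iota^{-1}$.

This point does not change if we negate all the $\gamma_v$, since that corresponds to the shift $[1]$. Nor does it change if we relabel by a reflection of the grid, transporting the colouring. By parallel transport, a seed at $t$ defines a section of $\E$ near $t$.

Let $p_a$ and $q_{a'}$ be the monic Chebyshev polynomials defined by
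\[p_a(2A\cos\theta)=2A^n\cos n\theta,\qquad q_{a'}(2A'\cos\theta)=2A'^m\cos m\theta,\]
where $a=A^2$ and $a'=A'^2$. Let $V\subset\Hit$ be the family of polynomials $p_a(y)-q_{a'}(z)$. Their coefficients of $y^{n-2}$ and $z^{m-2}$ are $-na$ and $ma'$, and the other coefficients are polynomials in $(a,a')$. So there are polynomial coordinates on $\C^\mu$ in which $V=\C^2\times\{0\}$. We restrict to a small product of balls in these coordinates.

Put $\alpha=A^n$, $\beta=A'^m$ and $\tau=\alpha/\beta$. The function $u=p_a(y)/2=q_{a'}(z)/2$ exhibits the curve as a cover of the $u$-plane of degree $nm$, branched over $\pm\alpha$ and $\pm\beta$. The curve is singular exactly when $\alpha=\pm\beta$.

Suppose that $\alpha\beta\neq0$ and $\tau\notin\R$. Cut the $u$-plane along the four rays running radially outwards from $\pm\alpha$ and $\pm\beta$. Label the roots of $p_a(y)=2u$ as
\[y_k(u)=2A\cos\theta_k,\qquad (k-1)\pi/n<\operatorname{Re}\theta_k<k\pi/n,\qquad 1\leq k\leq n.\]
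The roots $y_i$ and $y_{i+1}$ collide at $u=(-1)^i\alpha$. Put $e_i=[y_i]-[y_{i+1}]$. Define $z_l(u)$ and $f_j=[z_j]-[z_{j+1}]$ in the same way.

Let $\gamma_{ij}$ be the lift of the straight segment from $(-1)^i\alpha$ to $(-1)^j\beta$ with coefficient $e_i\otimes f_j$. This is a signed sum of four arcs. It is a cycle, because $e_i$ vanishes at one end and $f_j$ at the other. Call $(i,j)$ \emph{black} if $\Im((-1)^{i+j}\tau)>0$, and \emph{white} otherwise.

For $\tau\notin\R$ define the integral along a straight segment
\[J(\tau)=\int_\tau^1 g_n(v/\tau)\,dg_m(v),\qquad g_n(w)=\sin\Bigl(\frac{\arccos w}{n}\Bigr),\]
where $0\leq\operatorname{Re}\arccos w\leq\pi$.

\begin{lemma}\label{lem:basis}
The cycles $\gamma_{ij}$ form a basis of $H_t$, and
\begin{equation}\label{eq:period}
Z_t(\gamma_{ij})=16AA'\sin\frac{i\pi}{n}\,\sin\frac{j\pi}{m}\;J\bigl((-1)^{i+j}\tau\bigr).
\end{equation}
\end{lemma}
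\begin{proof}
The curve retracts onto the preimage of the cross joining $0$ to the four branch points. Let $L\subset\ZZ^n$ and $L'\subset\ZZ^m$ be the sublattices spanned by the $e_i$ and the $f_j$. A cycle on this graph assigns an element of $\ZZ^n\otimes\ZZ^m$ to each leg. These elements must vanish at the tips of the legs and sum to zero.

The legs at $\pm\alpha$ together contribute an arbitrary element of $L\otimes\ZZ^m$, and the legs at $\pm\beta$ an arbitrary element of $\ZZ^n\otimes L'$. Hence
\[H_t\cong(L\otimes\ZZ^m)\cap(\ZZ^n\otimes L')=L\otimes L',\]
and $\gamma_{ij}$ corresponds to $e_i\otimes f_j$.

The period of $\gamma_{ij}$ is the integral of $(y_i-y_{i+1})\,d(z_j-z_{j+1})$ along the segment. We have
\[y_i-y_{i+1}=4A\sin(i\pi/n)\,g_n((-1)^iu/\alpha),\]
and similarly for $z$. Substituting $v=(-1)^ju/\beta$ gives \eqref{eq:period}.
\end{proof}

So the black periods lie on one ray and the white periods on another. The next lemma controls the angle between these rays. It is proved in Appendix~\ref{app}.

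\begin{lemma}\label{lem:est}
Let $\Im\tau>0$, and let $\varkappa=\arg(\tau-1)-\arg(\tau+1)\in(0,\pi)$. Then $J(\pm\tau)\neq0$ and
\begin{equation}\label{eq:est}
\frac\pi n-\varkappa\ \leq\ \arg\frac{J(-\tau)}{J(\tau)}\ \leq\ \pi-\frac\pi m-\varkappa .
\end{equation}
Moreover, as $(A,A')$ tends to a nonzero limit, the period \eqref{eq:period} stays away from $0$ unless $(-1)^{i+j}\tau$ tends to $1$.
\end{lemma}

By \eqref{eq:est}, the angle between the two rays is at most $\pi-\pi/\max(n,m)$. Thus $(\gamma_{ij})$ is a seed, and defines a point $s(t)\in\E$.

Replacing $A$ by $-A$ replaces $\gamma_{ij}$ by $-\gamma_{n-i,j}$ and preserves the colours of the cycles. The same holds for $A'$. So $s(t)$ depends only on the point $t\in V$.

\subsection{Walls}
Now let $\tau$ cross the real axis at a point other than $0$ and $\pm1$. Call $(i,j)$ \emph{short} if $\tau_0=(-1)^{i+j}\tau$ is positive there, and \emph{long} otherwise. Let $\gamma^+_v$ and $\gamma_v^-$ be the limits of the bases from the sides $\Im\tau_0>0$ and $\Im\tau_0<0$. The short vertices are black on the first side and white on the second.

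\begin{lemma}\label{lem:wall}
For short $k$ we have $\gamma_k^-=-\gamma_k^+$. For long $w$ we have
\[\gamma_w^-=\gamma_w^++\sum_k\gamma_k^+,\]
where $k$ runs over the horizontal neighbours of $w$ if $\tau_0<1$, and over the vertical neighbours if $\tau_0>1$.
\end{lemma}
\begin{proof}
We treat the case $0<\tau<1$ and the segments ending at $\beta$, so $j$ is even. The other cases follow by changing the signs of $\alpha$ and $\beta$ and exchanging $y$ with $z$.

In the limit, the interval from $\alpha$ to $\beta$ runs along the cut issuing from $\alpha$. The segments of $\gamma^+$ approach it from one side, and those of $\gamma^-$ from the other. The labels of the $z$-roots are not affected. The labels of the $y$-roots on the two sides differ by the transpositions $(i,i+1)$ with $i$ even. These send $e_i$ to $-e_i$ for $i$ even, and to $e_{i-1}+e_i+e_{i+1}$ for $i$ odd, where $e_0=e_n=0$.

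For $i$ even, the segment is the interval from $\alpha$ to $\beta$, and we get the first formula. For $i$ odd, the segment is the interval from $-\alpha$ to $\alpha$, on which the two labellings agree, followed by the interval from $\alpha$ to $\beta$. This gives the second formula.
\end{proof}

\begin{proposition}\label{prop:plane}
The map $s$ extends to a section of $\E$ over $V\setminus\Delta$.
\end{proposition}
\begin{proof}
We work in the $(A,A')$-plane. Consider a point outside $\Delta$ at which $\tau$ is real or infinite. A small neighbourhood of it is divided by the walls $\tau\in\R$ into finitely many sectors. There are two sectors if $AA'\neq0$, and $2n$ or $2m$ otherwise.

The basis in each sector extends to the whole neighbourhood by parallel transport. By Lemma~\ref{lem:est}, it is still a seed at the given point, so it defines a section nearby. It suffices to show that the sections of two adjacent sectors agree at the points of their common wall, for then they agree on the whole neighbourhood.

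Exchanging $y$ and $z$ inverts $\tau$. This exchanges black with white and horizontal with vertical, so it preserves the quiver. We may therefore assume $0<\tau_0<1$.

Here $\varkappa=\pi$. By \eqref{eq:est}, the black simples of the seed $\gamma^+$ have a common phase $\phi_b$, which is strictly larger than the phase of the white simples. Let $I$ be the set of black vertices. The arrows leaving $I$ are the horizontal ones. So by (T1) and Lemma~\ref{lem:wall}, the simples of $\h_I^\flat$ have classes $\gamma^-_v$. Their phases lie in $[\phi_b-1,\phi_b)$.

Lemma~\ref{lem:tilt}, with $\phi$ slightly less than $\phi_b$, now shows that $\h_I^\flat$ is a heart of the same stability condition. By (T1) and Lemma~\ref{lem:grid}, it is the standard heart for the opposite colouring. Hence the seeds $\gamma^+$ and $\gamma^-$ define the same point of $\E$.
\end{proof}

\subsection{Nodes}

\begin{proposition}\label{prop:node}
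Every nonzero $t_0\in V\cap\Delta$ has a neighbourhood $O$ in $\C^\mu$ such that $s$ extends from $(O\cap V)\setminus\Delta$ to $O\setminus\Delta$. The local monodromies of this section are the spherical twists along the simples whose periods vanish at $t_0$.
\end{proposition}
\begin{proof}
At $t_0$ we have $\tau_0=1$. The curve has one node for each short vertex $k$, and no other singularities. The cycle $\gamma_k$ is the vanishing cycle of this node. Let $I$ be the set of short vertices, and let $O$ be a polydisc in coordinates as in (P2), with $x_k=Z_t(\gamma_k)$.

Choose a base point in $O\cap V$, close to $t_0$, with $|\tau_0|=1$ and $\Im\tau_0>0$. There $I$ is the set of black vertices. Use the seed at the base point to fix a heart $\h$ and an isomorphism $\iota$. Extend $\iota$ over the universal cover $\widetilde O$ of $O\setminus\Delta$.

\emph{The monodromy.} Go once anticlockwise around $\tau_0=1$ inside $V$. Each $x_k$ winds once, because the critical value at the node is $\pm2\beta(\tau_0-1)$. So the monodromy of this loop is $\prod_kT_k$.

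The loop crosses the wall $\tau_0<1$ downwards and the wall $\tau_0>1$ upwards. By Lemma~\ref{lem:wall}, its monodromy therefore sends
\[\gamma_w+\sum_{k\in I}(a_{kw}-a_{wk})\gamma_k\quad\text{to}\quad\gamma_w\]
for each white $w$. Comparing coefficients gives $\langle\gamma_k,\gamma_w\rangle=a_{wk}-a_{kw}=\chi(S_k,S_w)$. Cycles of the same colour are disjoint. Hence $\iota$ is an isometry, and
\begin{equation}\label{eq:mono}
\iota\circ T_k^{-1}=[\Phi_k]\circ\iota .
\end{equation}

\emph{The hearts.} By \eqref{eq:period} and Lemma~\ref{lem:est}, the white periods have nonzero limits at $t_0$, of a common phase $\phi_0$. At the base point we have $\varkappa=\pi/2$. So \eqref{eq:est} shows that the phase $\phi_k$ of $x_k$ can be chosen there with $|\phi_k-\phi_0|<\frac12$. Continue $\phi_k$ to a real function on $\widetilde O$, and define $l\colon\widetilde O\to\ZZ^I$ by
\[\phi_k-l_k\in(\phi_0-\tfrac12,\phi_0+\tfrac12].\]

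We claim that, after shrinking $O$, the simples of the heart $\h_l$ of (T2) have phases in this same interval. For the simples $S_k[-l_k]$ this holds by definition.

The remaining simples have classes in $\gamma_w+\sum_k\ZZ\gamma_k$. Consider first the region where $l\in\{0,1\}^I$. There only finitely many classes occur and the $\phi_k$ are bounded. By (P2), the central charges of these simples are close to the limits of the $Z_t(\gamma_w)$, so the claim holds.

The deck transformation about $x_k=0$ increases $l_k$ by $2$. By (T2) it replaces $\h_l$ by $\Phi_k\h_l$, and by \eqref{eq:mono} it replaces the central charge $Z$ by $Z\circ[\Phi_k]^{-1}$. So the claim holds everywhere.

We obtain at each point of $\widetilde O$ a stability condition $\sigma$ with
\[\P(\phi_0-\tfrac12,\phi_0+\tfrac12]=\h_l .\]
The deck transformation about $x_k=0$ acts on the pair $(\iota,\sigma)$ as $\Phi_k$.

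\emph{Continuity.} Fix a point of $\widetilde O$, with value $l$. For small $\eta>0$, the simples of $\h_l$ have phases in the open interval $(\phi_0-\frac12+\eta,\phi_0+\frac12+\eta)$. So $\h_l$ defines a continuous family $\sigma'$ near this point.

At a nearby point, let $I'$ be the set of $k$ with $\phi_k-l_k>\phi_0+\frac12$. The heart used to define $\sigma$ there is the tilt of $\h_l$ at $I'$. Lemma~\ref{lem:tilt}, with $\phi=\phi_0+\frac12$, gives $\sigma'=\sigma$. So $\sigma$ is continuous.

Thus $(\iota,\sigma)$ descends to a section of $\E$ over $O\setminus\Delta$. It agrees with $s$ at the base point, and so at all points of $V\setminus\Delta$ near $t_0$.
\end{proof}

\section{The main results}\label{sec:main}

Let $\Aut^\circ\D$ be the group of autoequivalences preserving $\Stab^\circ(\D)$, modulo those that act trivially on it.

\begin{theorem}[Stability conditions from spectral curves]\label{thm:main}
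Let $M$ be $\Hit\setminus\Delta$, or $B\setminus\Delta$ for a suitable neighbourhood $B$ of $0\in\C^\mu$. There are a holomorphic map $\sigma\colon\widetilde M\to\Stab^\circ(\D)$ and a flat isometry $\iota\colon H_t\to K_0(\D)$ satisfying \eqref{eq:main}. The map $\sigma$ is equivariant for a homomorphism
\[\rho\colon\pi_1(M)\to\Aut^\circ\D .\]
It is an immersion in the first case and a local biholomorphism in the second.
\end{theorem}
\begin{proof}
Propositions~\ref{prop:plane} and \ref{prop:node} verify the hypotheses of Theorem~\ref{thm:ext}. So $s$ extends to a section of $\E$ over $B\setminus\Delta$, where $B=\widehat U$.

Next we pass to $\Hit$. For $\lambda>0$, the substitution $(y,z)\mapsto(\lambda^my,\lambda^nz)$ identifies $X_t$ with $X_{\lambda\cdot t}$, where
\[(\lambda\cdot t)_{ij}=\lambda^{nm-mi-nj}\,t_{ij}.\]
It multiplies all periods by $\lambda^{n+m}$. So rescaling central charges lifts this action to the space $\E$ formed over $\Hit\setminus\Delta$.

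All the exponents are positive on $\Hit$. Hence, given $t\in\Hit\setminus\Delta$, the point $\lambda\cdot t$ lies in $B$ for small $\lambda$. The point $\lambda^{-1}\cdot s(\lambda\cdot t)$ then varies continuously with $\lambda$ in the discrete fibre of $\E$ over $t$. So it is independent of $\lambda$, and defines a section over all of $\Hit\setminus\Delta$.

In either case, lift the section along the covering $\widetilde\E\to\E$, starting at a seed. This gives $\iota$ and $\sigma$ on $\widetilde M$, and \eqref{eq:main} holds by the definition of $\widetilde\E$. The map $\sigma$ is continuous with holomorphic central charge, so it is holomorphic. Its image is connected and contains a stability condition with the standard heart, so it lies in $\Stab^\circ(\D)$. The proof of Proposition~\ref{prop:node} shows that $\iota$ is an isometry at one point, hence everywhere.

A deck transformation of $\widetilde M$ changes the lift by an autoequivalence. This autoequivalence is unique up to one that acts trivially on $K_0(\D)$ and fixes a point of $\Stab^\circ(\D)$. Such an autoequivalence acts trivially on the whole component. This defines $\rho$.

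The last assertion follows from (P1), together with scaling in the case of $\Hit$.
\end{proof}

\begin{corollary}[Spherical twists as monodromy]\label{cor:ST}
For $M=B\setminus\Delta$, the image of $\rho$ is the image of the spherical twist group $\ST$ in $\Aut^\circ\D$.
\end{corollary}
\begin{proof}
Take the base point on an arc $|\tau|=1$, $\Im\tau>0$ in $V$. The heart is constant along this arc. The black periods vanish at one end of the arc and the white periods at the other. By Proposition~\ref{prop:node}, the image of $\rho$ contains every $\Phi_v$.

For the converse, let $U\subset\widehat U=B$ be as in the proof of Theorem~\ref{thm:ext}. We first show that $\pi_1(U\setminus\Delta)\to\pi_1(M)$ is onto. The connected covering of $M$ corresponding to the image of this map has a section over $U\setminus\Delta$. It has the disc property, by Hurwitz's theorem and homotopy lifting. By Corollary~\ref{cor:GR} it has a global section, so it is trivial.

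Call a heart \emph{good} if the twists along its simples generate $\ST$. By (T1), goodness is preserved by the tilts used in Section~\ref{sec:cheb} and by their inverses. It is also preserved by shifts. Along a path in $U\setminus\Delta$, the hearts used to construct the section change only by these operations. So each element of the image of $\rho$ is represented by an autoequivalence taking the standard heart to a good heart. Such an autoequivalence normalises $\ST$.

Finally, $\pi_1(M)$ is normally generated by one meridian of each irreducible component of $\Delta\cap B$. Each component meets $U$, since otherwise the reciprocal of its equation would extend from $U$ to $\widehat U$. So we may take the meridians to be loops about divisors $x_k=0$, as in Proposition~\ref{prop:node}. These map to twists along simples of good hearts, which lie in $\ST$. Hence the image of $\rho$ is contained in the image of $\ST$.
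\end{proof}

Theorem~\ref{thm:intro} follows from Theorem~\ref{thm:main} and Corollary~\ref{cor:ST}.

\begin{remark}
The corollary remains true for every smaller connected neighbourhood of the origin, because the arc in its proof can be scaled down. L\"onne \cite{Loe} gave a finite presentation of the local fundamental group of the discriminant complement. So the image of $\ST$ in $\Aut^\circ\D$ is a quotient of L\"onne's group. Injectivity of $\rho$ on this group would be the higher rank form of the presentation theorem of \cite{QZ}. We leave this open.
\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem:est}}\label{app}

Put $\nu=1/n$ and $\nu'=1/m$. With $\psi=\arccos w$, define
\[G(w)=\frac{\sin\nu\psi}{\sin(\psi/2)},\qquad K(w)=\frac{\cos\nu'\psi}{\cos(\psi/2)}.\]
Here $\sin(\psi/2)=\sqrt{(1-w)/2}$ and $\cos(\psi/2)=\sqrt{(1+w)/2}$, with principal square roots. We have
\[g_n(w)=G(w)\sin(\psi/2),\qquad g_m'(w)=-\frac{\nu'K(w)}{2\sin(\psi/2)}.\]
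Substituting $v=\tau+x(1-\tau)$ gives
\begin{equation}\label{eq:J}
-J(\tau)=\frac{\nu'}2\sqrt{1-1/\tau}\,\sqrt{1-\tau}\int_0^1\sqrt{\frac x{1-x}}\;G(v/\tau)\,K(v)\,dx .
\end{equation}
Let $\Im\tau>0$, and put $\vartheta=\arg\tau$ and $\kappa_\pm=\arg(\tau\pm1)$. We bound the argument of each factor in \eqref{eq:J}.

The product of the two square roots has argument $\kappa_--\vartheta/2-\pi/2$.

For $G$, we use the classical identity $G(w)=2\nu\,{}_2F_1(\frac12-\nu,\frac12+\nu;\frac32;\frac{1-w}2)$. By Euler's integral, $G(w)$ is a positive multiple of
\[\int_0^1\xi^{\nu-\frac12}(1-\xi)^{-\nu}\Bigl(1+\xi\,\frac{w-1}2\Bigr)^{\nu-\frac12}d\xi .\]
For $w=v/\tau$, the quantity in large brackets lies on the segment from $1$ to $1/\tau$. So its argument lies in $[-\vartheta,0]$, and
\[0\leq\arg G(v/\tau)\leq(\tfrac12-\nu)\vartheta .\]

For $K$, write $\arccos v=p-iq$, where $0<p<\pi$ and $q>0$. For $0\leq\lambda\leq\frac12$, the argument of $\cos\lambda(p-iq)$ is $\arctan(\tan\lambda p\,\tanh\lambda q)$. This increases with $\lambda$. At $\lambda=\frac12$ it equals $\frac12\arg(1+v)$, which is at most $\vartheta/2$. Hence
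\[-\vartheta/2\leq\arg K(v)\leq0 .\]

The integrand of \eqref{eq:J} thus lies in a sector of opening $(1-\nu)\vartheta<\pi$. So $J(\tau)\neq0$, and
\begin{equation}\label{eq:arg1}
\arg(-J(\tau))\in\kappa_--\tfrac\pi2+[-\vartheta,\,-\nu\vartheta].
\end{equation}
Apply this to $-\bar\tau$, and use $J(\bar\tau)=\overline{J(\tau)}$. We get $J(-\tau)\neq0$ and
\begin{equation}\label{eq:arg2}
\arg(-J(-\tau))\in\kappa_+-\tfrac\pi2+[\nu(\pi-\vartheta),\,\pi-\vartheta].
\end{equation}
Since $\varkappa=\kappa_--\kappa_+$, subtracting \eqref{eq:arg1} from \eqref{eq:arg2} gives
\[\arg\bigl(J(-\tau)/J(\tau)\bigr)\in[\nu\pi-\varkappa,\ \pi-\varkappa].\]

Integration by parts shows that exchanging $n$ and $m$ replaces $J(\tau)$ by $J(1/\tau)$. The map $\tau\mapsto1/\bar\tau$ replaces $\varkappa$ by $\pi-\varkappa$. So the same ratio also has argument in $[-\varkappa,\ \pi-\nu'\pi-\varkappa]$. Both intervals lie in $(-\pi,\pi)$, and their intersection is the interval in \eqref{eq:est}.

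It remains to bound the periods from below. The sector above has opening at most $(1-\nu)\pi$. So the modulus of the integral in \eqref{eq:J} is at least a fixed positive multiple of the integral of the modulus. The boundary values of $G$ and $K$ on the real axis do not vanish. By Fatou's lemma, $|J(\tau)|$ stays away from $0$ as $\tau$ tends to a real number other than $0$ and $1$.

As $w\to\infty$, the modulus $|G(w)|$ is asymptotic to a positive multiple of $|w|^{\nu-1/2}$. So Fatou's lemma also shows that $|\tau|^\nu|J(\tau)|$ stays away from $0$ as $\tau\to0$. Since $|AA'|=|\tau|^\nu|\beta|^{\nu+\nu'}$, this settles the limit $A\to0$. The limit $A'\to0$ follows by exchanging $n$ and $m$. \qed

\end{document}
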